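\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf F}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
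\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\sgn}{sgn}

\title[Parity of Polynomial Automorphisms]{Parity of Polynomial Automorphisms\\
over Finite Fields of Characteristic Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a field with \(q=2^m\ge4\) elements, every polynomial automorphism of
affine \(n\)-space permutes the rational points evenly. This answers a
question of Maubach in every dimension. It follows that, over any finite
field, tame automorphisms and arbitrary automorphisms induce the same
permutations. We express the sign as a secondary trace of Frobenius on the
ideal of the diagonal, on which the interchange of factors has a single
Cartier quotient as its Tate cohomology. Resolution of singularities is not
assumed. In its place we prove an approximate form of local uniformization
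and a finiteness theorem for the cohomology of affine space at infinity.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial automorphism \(g\) of \(\bA^n\) over \(\F_q\) permutes the
finite set \(\F_q^n\). For \(q=2\), the substitution
\(x_1\mapsto x_1+x_2\cdots x_n\) is a transposition. No odd permutation
occurs over any larger field of characteristic two: by
Theorem~\ref{thm:parity},
\[
 \sgn\bigl(g\mid\F_q^n\bigr)=1\qquad(q=2^m\ge4,\ n\ge1).
\]

Maubach proved that, for \(n\ge2\), the tame automorphisms induce the full
symmetric group of \(\F_q^n\) when \(q\) is odd or \(q=2\), and the
alternating group otherwise \cite{Maubach}. He asked whether an odd
automorphism exists in the remaining cases, since it would be wild for an
elementary reason. For \(n=2\) none exists, by the Jung--van der Kulk
theorem. Maubach and Willems excluded the automorphisms of \(\bA^3\) that
fix a variable \cite{MW}. Cantat studied the analogous problem for
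birational permutations \cite{Cantat}. For the projective plane, evenness is
due to Asgarli, Lai, Nakahara and Zimmermann \cite{ALNZ} and to Genevois,
Lonjou and Urech \cite{GLU}. Two recent papers address the surrounding
questions by other methods. Kuroda proves that Nagata's automorphism is wild
in characteristic at least seven \cite{Kuroda}, and Bara\'nczuk and
\'Slusarski use an iterated Cartier flux to show that tame groups over finite
fields are not finitely generated \cite{BS}. Our argument applies directly
to an arbitrary automorphism and does not factor it into simpler maps.

Part of our argument has a parallel in Ma's study of automorphism groups of Cartan type
\cite{Ma}. There a filtration is compared with a de Rham complex, so that
the relevant operation fails to be surjective only by a Cartier quotient.
Taking \(p\)-th powers multiplies the depth, and the remaining obstructions
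are secondary invariants, controlled by Frobenius weights. Ma works in
characteristic at least five. In our setting, let \(I\subset k[x]\otimes k[x]\) be the ideal of
the diagonal, let \(\sigma\) interchange the factors, and put
\(\eps=1+\sigma\). The symbol of \(\eps\) for the \(I\)-adic filtration is
the differential, and
\[
 (I\cap\ker\eps)/\eps I\simeq k[x]/k[x_1^2,\ldots,x_n^2].
\]
This is our Cartier quotient, and it lies in depth one. The \(q\)-th power
carries \(I\) at least three steps deeper. Three steps suffice to give
Frobenius a secondary trace with values in \(\Omega_{k[\sigma]/k}\), and one
coefficient of this trace counts the inversions of \(g\).

Frobenius also multiplies orders of vanishing at infinity. This allows the
trace to be computed with any positive weight at infinity, and for small
weights all cohomology vanishes. The difficulty is that \(g\) need not
preserve any compactification. We therefore work on the Riemann--Zariski
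space, and prove that its cohomology is finite enough for traces to exist.

Several ingredients adapt classical ideas. Coherent trace formulas for
Frobenius are found in \cite{Deligne,Fulton}, and Berlekamp's discriminant
detects parity in characteristic two by a sum over pairs \cite{Berlekamp}.
Lemma~\ref{lem:line} is a weighted algebraic form of the vanishing theorem
of Bartenwerfer and van der Put \cite{Bartenwerfer,vdPut}, and we follow van
der Put in fibring by lines. Lemma~\ref{lem:jacobian} is modelled on the
Jacobian theorem of Lipman and Sathaye \cite{LS}, with a normalization
device as in \cite{Kedlaya}. Proposition~\ref{prop:uniformization} uses
MacLane's key polynomials \cite{MacLane}. The construction of
Section~\ref{sec:systems} imitates the trace of a completely continuous
operator \cite{Serre}.

\begin{remark}[Homological conventions]
Derived categories are regarded as \(k\)-linear stable \(\infty\)-categories.
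In them, \(\Hom\) is the mapping complex, tensor products are derived, and
diagrams are homotopy coherent. Unadorned tensor products are over \(k\).
\end{remark}

\section{Valuations, weights, and coefficients}

Throughout, \(k=\F_q\) with \(q=2^m\ge4\), \(X=\bA^n_k\), and
\(K=k(x_1,\ldots,x_n)\). Fix an automorphism \(g=(g_1,\ldots,g_n)\) of \(X\)
and an integer \(d\ge\max(\deg g,\deg g^{-1})\). Let
\(\Gamma\subset\bP^n\times\bP^n\) be the closure of its graph; it contains
\(X\) as an open subset. The \(q\)-power endomorphism of a \(k\)-scheme is
denoted by \(\Fr\).

\subsection{Riemann--Zariski spaces}

For a subring \(R\) of a field \(L\), let \(\fZ(L/R)\) be the space of
valuation rings of \(L\) containing \(R\). Its structure sheaf \(\cO\) has
these rings as stalks. We write \(\fZ(R)\) when \(L\) is the fraction field
of \(R\). Valuations are written multiplicatively, and rational powers are
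taken in the divisible hull of the value group.

We use the following standard facts \cite{FK}. The space \(\fZ(L/R)\) is
spectral. If \(L\) is finitely generated over the fraction field of \(R\),
it is the inverse limit of its \emph{models}, the integral projective
\(R\)-schemes \(Y\) with function field \(L\). Cohomology of spectral spaces
commutes with filtered colimits of sheaves and turns cofiltered limits of
spaces into colimits. With \(\rho_Y\) the projection, this gives
\begin{equation}\label{eq:limit}
 H^i(\fZ(L/R),\mathcal F)=\varinjlim_YH^i(Y,\rho_{Y*}\mathcal F).
\end{equation}
It also shows that the stalk at \(V\) of a higher direct image along
\(\fZ(L/R)\to\fZ(L_1/R)\) is the cohomology of \(\fZ(L/V)\). For all sheaves
\(\mathcal F\) used below, the sheaves \(R^i\rho_{Y*}\mathcal F\) are
quasi-coherent.

\subsection{Weights}

A \emph{weight} is a pair \(w=(a,b)\) of positive rational numbers. Weights
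are ordered componentwise, and \(w\ll w'\) means that both inequalities are
strict. On \(\fZ=\fZ(K/k)\) put
\[
 h_w=\max_i\bigl(1,|x_i|^a,|g_i|^b\bigr),\qquad
 J_w=\{f\in K:|f|\,h_w\le1\}\subseteq\cO.
\]
The ideal sheaves \(J_w\) decrease as \(w\) increases, and
\(J_w^2\subseteq J_{2w}\).

A family of quasi-coherent sheaves \(M_w\) on a variety, with transition
maps \(M_{w'}\to M_w\) for \(w\le w'\), is \emph{almost coherent} if these
maps have coherent image whenever \(w\ll w'\). The same term applies to
families indexed by rational numbers. Subfamilies and quotients inherit this
property. So do extensions, as one sees by inserting an intermediate weight.
Higher direct images under proper maps also preserve it.

\subsection{The coefficient algebra}

Put
\[
 A=k[\sigma]/(\sigma^2-1),\qquad\eps=1+\sigma .
\]
Then \(\eps^2=0\), and \(HH_1(A)=\Omega_{A/k}\) is free over \(A\) on
\(d\log\sigma\).

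Let \(\Lambda\) be the Auslander algebra of \(A\). A left \(\Lambda\)-module
is a pair \((P,L)\) of vector spaces with maps \(L\to P\to L\) whose
composite is zero. This finite-dimensional algebra has global dimension two.
An \(A\)-module \(P\) gives the \(\Lambda\)-module
\[
 \underline P=(P,\ker\eps),
\]
whose maps are the inclusion and \(\eps\). It is projective, because \(P\) is
a sum of copies of \(A\) and \(k\), and \(\underline A,\underline k\) are the
two indecomposable projectives.

Let \(e\in\Lambda\) be the projection to the first component, so that
\(e\Lambda e=A\), and put \(\fa=\Lambda e\Lambda\). Then
\(\fa\otimes^{\mathbf L}_\Lambda\underline P=(P,\eps P)\). Hence an inclusion
\(P'\subseteq P\) with \(P'\cap\ker\eps\subseteq\eps P\) induces
\begin{equation}\label{eq:step}
 \underline{P'}\longrightarrow\fa\otimes^{\mathbf L}_\Lambda\underline P.
\end{equation}
Define
\[
 \Psi=\fa\otimes^{\mathbf L}_\Lambda\fa\otimes^{\mathbf L}_\Lambda\fa,
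\]
and let \(\bH\) be the Hochschild complex of \(\Lambda\) over \(k\) with
coefficients in \(\Psi\). If \(P\) is free over \(A\), then
\(\Psi\otimes_\Lambda\underline P\to\underline P\) is an equivalence.

\begin{lemma}[Three steps]\label{lem:three}
The functor \(P\mapsto\underline P\) on free \(A\)-modules induces an
isomorphism \(\Omega_{A/k}\simeq H_1(\bH)\).
\end{lemma}

\begin{proof}
Put \(\mathfrak b=\Lambda e\otimes_A^{\mathbf L}e\Lambda\). Its Hochschild
complex over \(\Lambda\) is that of \(A\). Since \(e\fa=e\Lambda\), we have
\(\mathfrak b\otimes^{\mathbf L}_\Lambda\fa=\mathfrak b\). Let \(C_r\) be the
cone of the resulting map from \(\mathfrak b\) to the \(r\)-th derived tensor
power of \(\fa\). Then \(C_{r+1}=C_r\otimes^{\mathbf L}_\Lambda\fa\) and
\(C_re=0\). A right module \(M\) with \(Me=0\) satisfies
\(M\otimes_\Lambda\fa=0\), because \(\fa=\fa^2\). By induction, the homology
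of \(C_r\) lies in degrees at least \(r\). Thus the cone of
\(HH(A)\to\bH\) has no homology in degrees at most two.
\end{proof}

\section{Main theorems}

\begin{theorem}[Parity]\label{thm:parity}
Let \(q=2^m\ge4\) and \(n\ge1\). Every polynomial automorphism of \(\bA^n\)
over \(\F_q\) induces an even permutation of \(\F_q^n\).
\end{theorem}

\begin{corollary}[Induced permutations]
Let \(\F\) be any finite field and let \(n\ge2\). The automorphism group of
\(\bA^n_{\F}\) and its tame subgroup have the same image in the symmetric
group of \(\F^n\). This image is the alternating group if \(|\F|\) is even
and greater than two, and the full symmetric group otherwise.
\end{corollary}

\begin{proof}
The image of the tame subgroup is the stated group by \cite{Maubach}. Now
apply Theorem~\ref{thm:parity}.
\end{proof}

\begin{theorem}[Cohomology at infinity]\label{thm:infinity}
Let \(\rho:\fZ\to\Gamma\) be the projection.
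\begin{enumerate}
\item The restriction of \(R\rho_*J_w\) to \(X\) is \(\cO_X\).
\item If \(w=(a,b)\) and \(a,b\le1/d\), then \(H^i(\fZ,J_w)=0\) for all \(i\).
\item For every \(i\), the family \(R^i\rho_*J_w\) is almost coherent.
\end{enumerate}
\end{theorem}

\section{Cohomology at infinity}

\subsection{The line over a valuation ring}

\begin{lemma}[Weighted partial fractions]\label{lem:line}
Let \(V\) be a valuation ring of a field \(L\), and put
\(\mathfrak L=\fZ(L(T)/V)\). Let \(h=\max_j(1,|h_j|^{a_j})\), for finitely
many \(h_j\in L[T]\) and rational \(a_j>0\) with \(a_j\deg h_j\le1\). Let
\(J\) be the sheaf of functions \(u\) with \(|u|h\le1\). Then
\[
 H^i(\mathfrak L,J)=0\qquad(i>0).
\]
For every nonzero \(\phi\in L(T)\), the sheaf \(\cO\) has no higher
cohomology on the open subsets \(\{|\phi|\le1\}\) and \(\{|\phi|=1\}\).
\end{lemma}

\begin{proof}
The closed fibre of a model has dimension at most one. By prime avoidance,
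some two forms of the same degree have no common zero on that fibre, and
hence none on the model. The model is thus covered by two affine opens, with
preimages \(\{|f|\le1\}\) and \(\{|f|\ge1\}\) for some \(f\in L(T)\). By
\eqref{eq:limit}, \(J\) and every invertible sheaf have no cohomology in
degrees at least two.

For \(H^1\), we must split a section \(u\) of \(J\) on \(\{|f|=1\}\).
Replacing \(f\) by \(1/f\), we may assume that \(f(\infty)\) is not in the
maximal ideal of \(V\). The valuations trivial on \(L\) show that each finite
pole of \(u\) is a zero or pole of \(f\). Let \(u_-\in L(T)\) be the sum of
the principal parts of \(u\) at the zeros of \(f\). It suffices to prove
\begin{equation}\label{eq:split}
 |u_-|h\le1\ \text{ where }|f|\ge1,\qquad
 |u-u_-|h\le1\ \text{ where }|f|<1.
\end{equation}

Given a point of \(\mathfrak L\), embed the valued field \(L(T)\) in an
algebraically closed, nontrivially valued field \(\mathbb K\), and let \(z\)
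be the image of \(T\). For an open disc \(\Delta\subset\mathbb K\) with centre
\(\alpha\) and radius \(r\in|\mathbb K^\times|\), let \(\|\cdot\|_\Delta\) be
its Gauss valuation. Let \(u_\Delta\) be the sum of the principal parts of
\(u\) in \(\Delta\). We claim that
\begin{equation}\label{eq:disc}
 |u_\Delta(z)-1_\Delta(z)u(z)|\cdot\max(1,|z-\alpha|/r)\le\|u\|_\Delta .
\end{equation}
Normalize so that \(\alpha=0\) and \(r=\|u\|_\Delta=1\). Write
\(u=P/(Q_1Q_2)\) with integral coefficients, where \(Q_1\) is monic with its
roots in \(\Delta\) and \(Q_2(0)=1\). Then \(Q_2\) is a unit modulo \(Q_1\).
Hence \(u=P_1/Q_1+P_2/Q_2\) with \(P_1,P_2\) integral and
\(\deg P_1<\deg Q_1\), which gives \eqref{eq:disc}.

The hypothesis on degrees gives
\(h(z)\le h(\Delta)\max(1,|z-\alpha|/r)\), where \(h(\Delta)\) is the value at
the Gauss valuation. If \(\|f\|_\Delta=1\), then
\(\|u\|_\Delta h(\Delta)\le1\), and so
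\begin{equation}\label{eq:weighted-disc}
 |u_\Delta(z)-1_\Delta(z)u(z)|\,h(z)\le1 .
\end{equation}

Let \(\chi(\alpha,r)\) be \(1\) if \(\|f\|_\Delta<1\), and \(0\) otherwise.
For fixed \(\alpha\), the value \(\|f\|_\Delta\) is a continuous, piecewise
monomial function of \(r\). Thus \(\chi(\alpha,r)\) has finitely many jumps,
all at discs with \(\|f\|_\Delta=1\). It vanishes for large \(r\). For small
\(r\) it equals \(\chi(\alpha)\), where \(\chi\) is the indicator of
\(\{|f|<1\}\). The jump \(n_\Delta=\chi(\alpha,r^-)-\chi(\alpha,r^+)\) depends
only on \(\Delta\), and \(\chi(\alpha)=\sum_{\Delta\ni\alpha}n_\Delta\).
Applying this to \(z\) and to the poles of \(u\) gives the finite sum
\[
 u_-(z)-\chi(z)u(z)
 =\sum_\Delta n_\Delta\bigl(u_\Delta(z)-1_\Delta(z)u(z)\bigr).
\]
Now \eqref{eq:weighted-disc} proves \eqref{eq:split}.

In particular \(H^1(\mathfrak L,\cO)=0\). The sheaf \(\cO+\phi^j\cO\) is a
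quotient of \(\cO^2\) by an invertible sheaf, so it has no higher cohomology.
On sufficiently fine models, \(\{|\phi|\le1\}\) is the complement of the polar
Cartier divisor of \(\phi\). Its cohomology is therefore the colimit of these
groups over \(j\). Finally, \(\{|\phi|=1\}=\{|\phi+\phi^{-1}|\le1\}\).
\end{proof}

The functions on \(\{|T|\le1\}\) form the ring \(V[T]\). Removing one variable
at a time, we obtain
\begin{equation}\label{eq:acyclic}
 H^i(\fZ(k[z_1,\ldots,z_r]),\cO)=0\qquad(i>0).
\end{equation}

\subsection{Jacobian minors}

Let \(R\) be a domain generated by \(y_1,\ldots,y_s\) over a subring, and of
transcendence degree \(r\) over it. A \emph{Jacobian minor} of \(R\) is a
maximal minor of the Jacobian matrix of some \(s-r\) polynomial relations
among the \(y_i\). If \(\delta\) is such a minor and \(u,v\in R\) with
\(v\ne0\), the relation \(vY-u\) shows that
\begin{equation}\label{eq:adjoin}
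 v\delta\text{ is a Jacobian minor of }R[u/v].
\end{equation}

\begin{lemma}[Jacobian annihilators]\label{lem:jacobian}
Let \(R\) be a finitely generated \(k\)-domain. Every Jacobian minor
\(\delta\) of \(R\) over \(k\) annihilates \(H^i(\fZ(R),\cO)\) for \(i>0\).
\end{lemma}

\begin{proof}
Assume \(\delta\ne0\), and let \(z_1,\ldots,z_r\) be the generators whose
columns are omitted from it. Choose a Noether normalization
\(k[v_1,\ldots,v_r]\subseteq R\). There is a constant \(C\) with
\(|z_i|\le\max_j(1,|v_j|)^C\) at every valuation. Replace \(z_i\) by
\(z_i+v_i^{2M}\), where \(2M>C\). The differentials \(dz_i\) are unchanged. A
valuation ring containing all the new \(z_i\) contains all the \(v_i\), so
\(R\) is now finite over \(S=k[z_1,\ldots,z_r]\).

The element \(\delta\) lies in the zeroth Fitting ideal of \(\Omega_{R/S}\).
In particular the extension of fraction fields is separable. That Fitting
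ideal is the image of the zeroth Fitting ideal of the diagonal ideal in
\(R\otimes_SR\). Hence some \(\sum a_j\otimes b_j\) annihilates the diagonal
ideal and satisfies \(\sum a_jb_j=\delta\). Over the fraction fields it is
\(\delta\) times the separability idempotent, so
\[
 \delta u=\sum_ja_j\tr(b_ju).
\]

Let \(\nu:\fZ(R)\to\fZ(S)\) be the restriction map. The valuation rings
containing a given \(V\in\fZ(S)\) form the spectrum of its integral closure,
a Pr\"ufer domain. Thus \(R^i\nu_*\cO=0\) for \(i>0\). The displayed formula
factors multiplication by \(\delta\) on \(\nu_*\cO\) through a finite free
sheaf, and \eqref{eq:acyclic} applies.
\end{proof}

\subsection{Approximate uniformization}

Let \(K_0=\bigcup_Nk(\pi^{1/N})\), with its \(\pi\)-adic real valuation and
valuation ring \(\fo\). The ring \(\fo\) is perfect, and the value group is
dense. We use the following theorem of Gabber and Ramero: if a valuation ring
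\(V\) contains a perfect field \(k\), then \(\Omega_{V/k}\) is torsion-free
\cite[Corollary~6.5.21]{GR}.

\begin{proposition}[Approximate uniformization]\label{prop:uniformization}
Let \(|\cdot|\) be a real multiplicative seminorm on \(K_0[x_1,\ldots,x_r]\)
extending the valuation of \(K_0\), and let \(O\) be the localization at its
kernel. Put \(O^\circ=\{f\in O:|f|\le1\}\). For every finite set
\(E\subset O^\circ\) and every \(c<1\), there is a finitely generated
\(\fo\)-algebra \(R\) such that
\begin{enumerate}
\item \(E\subseteq R\subseteq O^\circ\);
\item \(R[1/\pi]=K_0[x_1,\ldots,x_r,1/f]\) for some polynomial \(f\);
\item some Jacobian minor \(\delta\) of \(R\) over \(\fo\) has \(|\delta|>c\).
\end{enumerate}
\end{proposition}

\begin{proof}
We induct on \(r\), taking \(R=\fo\) for \(r=0\). Write the elements of \(E\)
as fractions \(u_i/v\) of polynomials, scaled so that \(|v|<1\) is close to
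\(1\). By \eqref{eq:adjoin}, adjoining these fractions and \(\pi/v\)
multiplies a minor by a fixed power of \(v\). We may therefore assume that
\(E\) consists of polynomials of seminorm less than one.

Put \(x=x_r\). Let \(O_0\) be the local ring attached to the first \(r-1\)
variables, \(L\) its valued residue field, and \(V\) the valuation ring of
\(L\). The seminorm descends to \(L[x]\). Extend it to \(\mathbb K[x]\), where
\(\mathbb K\) is a completed algebraic closure of \(L\).

\emph{A key polynomial.}
For \(s>\inf_{\alpha\in\mathbb K}|x-\alpha|\), the set
\(\Delta=\{\alpha:|x-\alpha|<s\}\) is an open disc. Its Gauss norm satisfies
\(\|x-\alpha\|=\max(s,|x-\alpha|)\). Choose \(s\) so small that \(\|u\|<1\)
for all \(u\in E\). Let \(P\in L[x]\) be monic of least degree \(l\) among the
polynomials with a root \(\alpha\in\Delta\). By continuity of roots we may
take \(P\) separable. For the same reason \(P\) is irreducible over the
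completion of \(L\). Hence the valuation ring \(V'\) of \(L(\alpha)\) is the
integral closure of \(V\). A nonzero polynomial of smaller degree has no root
in \(\Delta\), so
\begin{equation}\label{eq:low-degree}
 |f|=\|f\|=|f(\alpha)|\qquad(f\in L[x],\ \deg f<l).
\end{equation}
On the other hand \(|P|<\|P\|\), so some \(K_0\)-multiple \(z\) of \(P\)
satisfies \(|z|<1<\|z\|\). If \(f=\sum_jf_jz^j\) with \(\deg f_j<l\), then
\(\|f_0\|=|f(\alpha)|\le\|f\|\). Repeating this for \((f-f_0)/z\) gives
\begin{equation}\label{eq:expansion}
 |f_j(\alpha)|\le\|f\|\,\|z\|^{-j}.
\end{equation}

\emph{An almost maximal order.}
Choose \(\varpi\in\fo\) with \(|\varpi|<1\) so close to \(1\) that
\[
 |\varpi|\ge\|z\|^{-1},\qquad |\varpi|\ge\|u\|\quad(u\in E),\qquad
 |\varpi|^{2l}>\max(c,|z|).
\]
By separability, \(V'\) lies in a free \(V\)-module of rank \(l\). Every ideal
of \(V\) contains a principal ideal with quotient killed by \(\varpi^{1/l}\).
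Applying this along a flag, we find a finitely generated submodule of \(V'\)
containing \(\varpi V'\). It generates a subalgebra \(M\), free of rank \(l\)
over \(V\).

The torsion of \(\Omega_{M/k}\otimes_MV'\) is killed by \(\varpi^2\). Indeed,
\(d\varpi=0\), so \(u\mapsto\varpi\,d(\varpi u)\) is a derivation from \(V'\)
to this module, and it extends \(\varpi^2d\). Thus multiplication by
\(\varpi^2\) factors through the torsion-free module \(\Omega_{V'/k}\).

\emph{The algebra.}
Represent a basis of \(M\) by polynomials \(e_1,\ldots,e_l\) of degree less
than \(l\). Lift these and \(z\) to \(O_0[x]\), preserving degrees. The
products \(e_iz^j\) form a basis of \(O_0[x]\). By \eqref{eq:expansion}, the
coordinates of \(1\), of the \(e_ie_j\), and of the elements of \(E\) have
seminorm at most one. By induction, choose an algebra \(R_0\subset O_0\)
containing these coordinates and having a Jacobian minor \(\delta_0\) with
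\[
 |\delta_0||\varpi|^{2l}>\max(c,|z|).
\]
We also arrange that \(R_0[1/\pi]\) contains the coefficients of \(z\) and of
the \(e_i\), and the inverse determinant of the coefficient matrix of the
\(e_i\). Then
\[
 R=\bigoplus_{i,j}R_0e_iz^j
\]
is a ring satisfying (1), and \(R[1/\pi]=R_0[1/\pi][x]\) gives (2).

\emph{The minor.}
Generate \(R\) by \(z\), the \(e_i\), and the \(s_0\) generators of \(R_0\).
Evaluate differentials of relations along the map \(R\to V'\) given by
\(x\mapsto\alpha\), and omit the column of \(z\). They become vectors in
\(V'^{\,s_0+l}\), which maps to the torsion-free module
\[
 N=(\Omega_{V/k}\otimes_VV')\oplus V'^{\,l}.
\]
The relations expressing \(1\) and the \(e_ie_j\) specialize at \(z=0\) to a
presentation of \(M\) over \(V\). Their differentials therefore generate the
kernel of \(N\to\Omega_{M/k}\otimes V'\). This kernel is free of rank \(l\),
and \(l\) of them form a basis. In any finitely generated submodule of \(N\)
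containing the kernel, its elementary divisors divide \(\varpi^2\). So the
exterior product of this basis is not divisible by any element of absolute
value less than \(|\varpi|^{2l}\).

The differentials of the relations defining \(\delta_0\) map to zero in \(N\),
and so does the direct summand of \(V'^{\,s_0+l}\) obtained by saturating
their span. Taking the exterior product of both sets of differentials gives a
Jacobian minor \(\delta\) of \(R\) with
\(|\delta(\alpha)|\ge|\delta_0||\varpi|^{2l}\). Write
\(\delta=\delta'+z\delta''\), with \(\deg_x\delta'<l\) and \(\delta''\in R\).
By \eqref{eq:low-degree}, \(|\delta'|=|\delta(\alpha)|>|z|\). Hence
\(|\delta|=|\delta'|>c\).
\end{proof}

\subsection{Finiteness}

\begin{proposition}\label{prop:finite}
Let \(B\) be a finitely generated \(k\)-algebra with fraction field \(K\). Let
\(0\ne t\in B\), and suppose that \(\Spec B[1/t]\) is open in \(X\). For
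rational \(s\), put \(J(s)=\{f:|f|\le|t|^s\}\). Then the family
\(H^i(\fZ(B),J(s))\) is almost coherent for every \(i\).
\end{proposition}

\begin{proof}
For \(i=0\) this follows from finiteness of normalization. Let \(i>0\), and
put
\[
 B_N=B[\pi^{1/N},(t/\pi)^{\pm1}],\qquad \mathfrak Y_N=\fZ(B_N).
\]
Over \(V\in\fZ(B)\), the space \(\mathfrak Y_N\) is the locus \(|\pi|=|t|\) in
the line with coordinate \(\pi^{1/N}\). Its functions are the Laurent
polynomials of Gauss norm at most one. Lemma~\ref{lem:line} therefore gives
\begin{equation}\label{eq:graded}
 H^i(\mathfrak Y_N,\cO)
 =\bigoplus_{s\in\frac1N\mathbf Z}H^i(\fZ(B),J(s))\,\pi^{-s}.
\end{equation}
Multiplication by \(\pi^\eta\) is the transition from \(s\) to \(s-\eta\).

Call a model of \(\mathfrak Y_N\) \emph{admissible} if it agrees with
\(\Spec B_N\) where \(\pi\ne0\). We claim the following. Given an admissible
model \(Y\) and a rational \(\eta>0\), there are a multiple \(N'\) of \(N\) and
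an admissible model \(Y'\) of \(\mathfrak Y_{N'}\) over \(Y\), such that
\(\pi^\eta\) kills the pullback map from \(R^j\rho_{Y*}\cO\) to
\(R^j\rho_{Y'*}\cO\) for all \(j>0\).

Let \(v\in\varprojlim_N\mathfrak Y_N\) have its centre in an affine open
\(\Spec C\) of \(Y\). If \(|\pi|_v=1\), the centre lies in \(\Spec C[1/\pi]\).
At every level this is open in \(\bA^{n+1}\), so the higher direct images
vanish there by \eqref{eq:acyclic}.

Suppose that \(|\pi|_v<1\). Comparison with the rational powers of \(\pi\)
defines a real multiplicative seminorm on \(\cO_v[1/\pi]\). This ring contains
\(K_0[x_1,\ldots,x_n]\), and its elements of seminorm less than one belong to
\(\cO_v\). Apply Proposition~\ref{prop:uniformization} to a set \(E\) of
generators of \(C\). By \eqref{eq:adjoin} we may include \(E\) among the
generators of \(R\). Multiply the other generators by \(\pi^{\eta'}\), with
\(\eta'>0\). The resulting algebra lies in \(\cO_v\) and has the same
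localization at \(\pi\). After clearing denominators in the relations, the
minor changes by \(\pi^{M\eta'}\), with \(M\) independent of \(\eta'\). We can
thus obtain a minor \(\delta\) with \(\pi^{\eta/2}/\delta\in\cO_v\). Adjoin
this fraction. By \eqref{eq:adjoin}, a Jacobian minor now divides
\(\pi^\eta\).

The ring \(\fo\) is a union of localizations of the rings \(k[\pi^{1/N'}]\).
For all sufficiently divisible \(N'\), the construction therefore descends to
a finitely generated \(k\)-algebra \(R'\) with
\[
 C'=C[\pi^{1/N'}]\subseteq R'\subseteq\cO_v,\qquad R'[1/\pi]=C'[1/f]
\]
for some \(f\in C'\), and with a Jacobian minor over \(k\) dividing
\(\pi^\eta\). By Lemma~\ref{lem:jacobian}, \(\pi^\eta\) kills the higher
cohomology of \(\fZ(R')\). After replacing \(f\) by a power, \(R'\) is
generated over \(C'\) by fractions \(u_j/f\) and \(\pi^{M'}/f\). So
\(\Spec R'\) is a chart of the blow-up of an ideal containing a power of
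\(\pi\).

By quasi-compactness, finitely many of these neighbourhoods cover the limit
space. Choose a common \(N'\), extend the ideals to \(Y\) at that level so
that they still contain a power of \(\pi\), and blow up their product. On the
resulting \(Y'\), the pullback map factors locally through groups killed by
\(\pi^\eta\). This proves the claim.

Pullback followed by multiplication by \(\pi^\eta\) is thus zero on the
positive rows of the Leray spectral sequence. Apply the claim \(i\) times. We
obtain a model \(Y'\) such that \(\pi^{i\eta}H^i(\mathfrak Y_N,\cO)\) lies in
the image of the finite \(B_{N'}\)-module \(H^i(Y',\rho_{Y'*}\cO)\). It
therefore generates a finite graded submodule of \eqref{eq:graded} at level
\(N'\). The degree-zero part of \(B_{N'}\) is \(B\), so each graded piece of
this submodule is finite over \(B\). Since \(N\) and \(\eta\) were arbitrary,
the proposition follows.
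\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinity}]
Over \(X\) we have \(J_w=\cO\), so (1) is \eqref{eq:acyclic}.

For (2), project to \(\fZ(k(x_1,\ldots,x_{n-1})/k)\). The higher direct images
vanish by Lemma~\ref{lem:line}. A section of \(J_w\) over a fibre is a
polynomial in \(x_n\) vanishing at infinity, so the direct image vanishes too.

For (3), fix \(w=(a,b)\) and choose \(M\) with \(Ma,Mb\) integral. Blow up on
\(\Gamma\) the fractional ideal generated by \(1\), the \(x_i^{Ma}\) and the
\(g_i^{Mb}\). This does not change \(X\). Where the ideal is generated by
\(1/t\), we have \(J_{sw}=J(s/M)\). Proposition~\ref{prop:finite} and the
Leray spectral sequence show that \(s\mapsto R^i\rho_*J_{sw}\) is almost
coherent. If \(w\ll w'\), then \(sw\le w'\) for some \(s>1\), which proves (3).
\end{proof}

\section{The filtration along the diagonal}\label{sec:diagonal}

Let \(Y\) be a model of \(K/k\) dominating \(\Gamma\), or an open subset of
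one, and let \(Y^{(2)}=(Y\times Y)/\sigma\). The symmetric square is covered by
the spectra of the rings \((R\otimes R)^\sigma\), for affine opens
\(\Spec R\subseteq Y\). On such an open, let \(J\) and \(J'\) be the sections
of \(\rho_{Y*}J_w\) and \(\rho_{Y*}J_{2w}\). We take \(Y\) normal, so that
these are ideals of \(R\). Write \(\bar z=\sigma z\), let
\(\mu:R\otimes R\to R\) be multiplication, and put \(I=\ker\mu\).

On \(Y^{(2)}\) define a complex of coherent \(\cO\otimes\Lambda\)-modules, in
degrees zero and one, by
\[
 \cE_w=\Bigl[\bigl(J\otimes J,\ \eps(J\otimes J)\bigr)
 \xrightarrow{\ \mu\ }(J',0)\Bigr].
\]
Put
\[
 P_1=I\cap(J'\otimes J'),\qquad P_2=I^2\,(J'\otimes J').
\]

\subsection{The Cartier quotient}

\begin{lemma}\label{lem:cartier}
We have \(P_1\cap\ker\eps=\eps(J'\otimes J')\), so that
\(H^0(\cE_{2w})=\underline{P_1}\). The map \(\eps z\mapsto d\mu(z)\) embeds
\((P_1\cap\ker\eps)/\eps P_1\) in \(\Omega_{K/k}\). In particular,
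\[
 P_2\cap\ker\eps\subseteq\eps P_1 .
\]
\end{lemma}

\begin{proof}
Since \(k\) is perfect, an invariant tensor in \(J'\otimes J'\) has the form
\(\eps z+f\otimes f\). Its image under \(\mu\) is \(f^2\), which gives the
first assertion. The image of \(\eps z\) under \(I/I^2\to\Omega_{K/k}\) is
\(d\mu(z)\). If it vanishes, then \(\mu(z)=f^2\) with \(f\in K\). The
valuative definition of \(J'\) gives \(f\in J'\). Hence
\(\eps z=\eps(z+f\otimes f)\in\eps P_1\).
\end{proof}

\subsection{The depth of fourth powers}

Put
\[
 \omega(z)=z^3\bar z+z^2\bar z^2+z\bar z^3
 =z\bar z\bigl(z\bar z+(\eps z)^2\bigr)=z^4+z(\eps z)^3,
\]
and define
\[
 Q=\{z^4+\omega(f\otimes1):z\in J\otimes J,\ f\in J'\}+\eps P_2,
 \qquad P_3=Q\cap I.
\]

\begin{lemma}\label{lem:fourth}
The set \(Q\) is an \(A\)-module, stable under multiplication by fourth powers
of invariant functions. It satisfies
\[
 P_3\subseteq P_2,\qquad\eps P_3=\eps Q,\qquad
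 P_3\cap\ker\eps\subseteq\eps P_2 .
\]
\end{lemma}

\begin{proof}
All congruences below are modulo \(\eps P_2\). With \(s=\eps z\) and
\(s'=\eps z'\), expansion gives
\[
 \omega(z+z')+\omega(z)+\omega(z')
 =\eps\bigl(z\bar z'(s^2+ss'+s'^2)\bigr).
\]
If \(z,z'\) both lie in \(J\otimes J\), or both lie in \(J'\otimes R\), then
\(z\bar z'\in J'\otimes J'\). So \(\omega\) is additive modulo \(\eps P_2\) on
each of these spaces.

Let \(y=(f\otimes1)u\), with \(f\in J'\) and \(u\in I\). The invariant element
\(u\bar u\) of \(I\) has the form \(\eps u'\). Therefore
\[
 \omega(y)=\eps\bigl((f\otimes f)\,u'\,(y\bar y+(\eps y)^2)\bigr)\equiv0 .
\]
For an invariant function \(t\), it follows that
\(t^4\omega(f\otimes1)\equiv\omega(\mu(t)f\otimes1)\). Thus \(Q\) is an
additive group stable under \(t^4\), and in particular a \(k\)-subspace.

For \(z=f\otimes f'\) with \(f,f'\in J\), put \(z_0=ff'\otimes1\). Then
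\(z\bar z=z_0\bar z_0\in J'\otimes J'\), and
\[
 \omega(z)+\omega(z_0)=\eps\bigl(z\bar z\,(z+z_0)^2\bigr)\equiv0 .
\]
By additivity, \(\omega(z)\equiv\omega(\mu(z)\otimes1)\) for every
\(z\in J\otimes J\).

The image of \(z^4+\omega(f\otimes1)\) under \(\mu\) is \((\mu(z)+f)^4\). It
vanishes exactly when \(f=\mu(z)\), so
\[
 P_3=\{z(\eps z)^3:z\in J\otimes J\}+\eps P_2\subseteq P_2 .
\]
The operator \(\eps\) sends both \(z(\eps z)^3\) and
\(z^4+\omega(f\otimes1)\) to \((\eps z)^4\). Hence
\(\eps Q=\eps P_3\subseteq Q\). Finally, \(R\otimes R\) is reduced, so
\((\eps z)^4=0\) forces \(z(\eps z)^3=0\).
\end{proof}

On the derived category of \(\cO\otimes\Lambda\)-modules on any \(k\)-variety,
write
\[
 \Phi=\Psi\otimes_\Lambda\Fr_* .
\]

\begin{proposition}[Frobenius gains three steps]\label{prop:frobenius}
The \(q\)-th power map lifts to a morphism
\[
 F:\cE_w\longrightarrow\Phi\cE_{2w},
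\]
naturally in \(w\) and \(Y\).
\end{proposition}

\begin{proof}
Since \(4\) divides \(q\), Lemma~\ref{lem:fourth} makes \(Q\) and \(P_3\)
coherent subsheaves of \(\Fr_*(J'\otimes J')\). Their defining formulas commute
with restriction. The \(q\)-th power gives
\[
 \cE_w\longrightarrow\bigl[(Q,\eps Q)\xrightarrow{\ \mu\ }(\mu Q,0)\bigr]
 \xleftarrow{\ \sim\ }(P_3,\eps P_3)
 =\fa\otimes^{\mathbf L}_\Lambda\underline{P_3}.
\]
By Lemmas~\ref{lem:fourth} and~\ref{lem:cartier}, the construction
\eqref{eq:step} applies to \(P_3\subseteq P_2\) and to \(P_2\subseteq P_1\).
Compose with these two maps and with \(\underline{P_1}\to\cE_{2w}\). Every
arrow used is natural at the level of complexes.
\end{proof}

\section{Secondary traces}

\subsection{Traces of Frobenius}

A \emph{pair} \((\cC,\Phi)\) is a compactly generated category with an
endofunctor preserving colimits. Its trace \(\Tr(\cC,\Phi)\) is the Hochschild
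complex of the category \(\cC^c\) of compact objects, with coefficients in
\(\Hom(-,\Phi-)\). A morphism of pairs is a functor \(p\) preserving colimits
and compact objects, together with a transformation \(p\Phi\to\Phi'p\).

We use the following standard properties \cite{BFN,BN,HSS}. The trace is
functorial in pairs and multiplicative under tensor products. It takes
localization sequences to exact triangles. A compact object \(E\) with a map
\(F:E\to\Phi E\) has a natural class \(k\to\Tr(\cC,\Phi)\). This class is
additive in \(F\) and in exact triangles, and is invariant under cyclic
permutation of a composite. For a smooth quasi-projective variety, the trace
of the endofunctor with kernel \(\mathcal K\) is the cohomology of the derived
restriction of \(\mathcal K\) to the diagonal.

For a closed subset \(Z\) of a smooth quasi-projective variety \(Y\), let
\(\cD_Z(Y)\) be the derived category of quasi-coherent
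\(\cO\otimes\Lambda\)-modules supported on \(Z\). We omit \(Z\) when \(Z=Y\).
As \(\Lambda\) has finite global dimension, the compact objects are the
bounded complexes with coherent cohomology.

\begin{lemma}[Localization at rational points]\label{lem:points}
For a line bundle \(\mathcal L\) on \(Y\), there is an equivalence, natural in
\(\mathcal L\),
\[
 \Tr(\cD_Z(Y),\mathcal L\otimes\Phi)
 \simeq\Bigl(\bigoplus_{y\in Z(k)}\mathcal L|_y\Bigr)\otimes\bH .
\]
Inverse and direct images act on the first factor only. For
\(\mathcal L=\cO\), restriction to an open subset or to the rational points
acts by restriction of functions. Direct image along a map \(p\) that is
proper on \(Z\) sends the basis vector \([y]\) to \([p(y)]\).
\end{lemma}

\begin{proof}
Multiplicativity splits off the factor \(\bH\). The graph of \(\Fr\) meets the
diagonal transversally in \(Y(k)\). This gives the formula and the assertion
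on restrictions for \(Z=Y\), and localization gives the general case. The
derived fibre at \(y\) of the skyscraper sheaf at \(y\) has as homology the
exterior algebra of the cotangent space. Frobenius is zero on it in positive
degrees, so the class of the skyscraper is \([y]\). This determines direct
images.
\end{proof}

\subsection{Nuclear systems}\label{sec:systems}

Let \(\cW\) be an open interval of positive rational numbers, or a product of
two such intervals. A \emph{system} in \((\cC,\Phi)\) is a contravariant
functor \(w\mapsto E_w\) on \(\cW\), with compatible maps
\(F:E_u\to\Phi E_w\) for \(w\le\frac32u\).

For objects \(E,M\) put
\[
 \Hom^c(E,M)=\Hom(-,M)\otimes_{\cC^c}\Hom(E,-)
 =\varinjlim_{M_0\to M}\Hom(E,M_0),
\]
where \(M_0\) runs over the compact objects mapping to \(M\). Call the system
\emph{nuclear} if
\begin{equation}\label{eq:nuclear}
 \varinjlim_{u\ll w}\Hom^c(E_u,M)\longrightarrow
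 \varinjlim_{u\ll w}\Hom(E_u,M)
\end{equation}
is an equivalence for all \(w\) and \(M\). This condition concerns only the
functor \(w\mapsto E_w\), and it is stable under cones.

It is equivalent to require that every transition \(E_w\to E_u\) with
\(u\ll w\) factor through a compact object. Necessity follows by lifting the
identity of \(M=E_u\). Sufficiency holds because \(\Hom^c=\Hom\) on compact
first arguments. Consequently morphisms of pairs preserve nuclear systems.
Moreover, a uniformly bounded system in \(\cD_Z(Y)\) with almost coherent
cohomology sheaves is nuclear, by induction on its truncations.

\begin{lemma}[The class of a system]\label{lem:class}
A nuclear system has a canonical class \(k\to\Tr(\cC,\Phi)\). The construction
is natural for morphisms of pairs, for equivalences of systems, and for
restriction to a smaller \(\cW\) or to a ray. For a constant system at a
compact object it gives the usual class.
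\end{lemma}

\begin{proof}
Let \(\mathcal N\) be the bimodule on \(\cW\) with \(\mathcal N(w,w')=k\) if
\(w'\ll\frac32w\), and zero otherwise. It is the colimit over \(u\ll w\) of the
bimodule defined by the condition \(w'\le\frac32u\). So \(F\) and
\eqref{eq:nuclear} give maps of bimodules
\[
\begin{split}
 \mathcal N(w,w')&\longrightarrow\varinjlim_{u\ll w}\Hom(E_u,\Phi E_{w'})\\
 &\xleftarrow{\ \sim\ }\varinjlim_{u\ll w}\Hom^c(E_u,\Phi E_{w'})
 \longrightarrow\Hom^c(E_w,\Phi E_{w'}).
\end{split}
\]
The Hochschild complex of the last bimodule is the double coend of
\(\Hom(M_0,\Phi E_w)\otimes\Hom(E_w,M_0)\) over \(w\in\cW\) and
\(M_0\in\cC^c\). Composition maps it to the coend of \(\Hom(M_0,\Phi M_0)\).
We obtain
\[
 HH(\cW,\mathcal N)\longrightarrow\Tr(\cC,\Phi).
\]

The source is the chain complex of the simplicial set of chains
\(w_0\le\cdots\le w_p\ll\frac32w_0\). We show that this set is contractible.
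It is a product when \(\cW\) is, so assume that \(\cW\) is an interval. Any
finite set of vertices lies in a finite set whose consecutive ratios are less
than \(\frac32\). On such a set the link of the largest vertex is a nonempty
simplex, so the vertices can be removed in turn without changing the homotopy
type.

The augmentation \(HH(\cW,\mathcal N)\to k\) is therefore an equivalence, and
this defines the class. Every arrow above is natural as stated. For a constant
compact system, the map factors through the same construction on a one-point
poset, which is the usual class.
\end{proof}

\subsection{Loops}

A \emph{loop} consists of two morphisms of pairs \(p_1,p_2:\cC_2\to\cC_1\), a
nuclear system \(E\) in \(\cC_2\) indexed by weights, and an equivalence of
one-parameter systems
\[
 p_1E_{(a,a/d)}\simeq p_2E_{(a/d,a)} .
\]
Suppose, as in Lemma~\ref{lem:points}, that \(\Tr\cC_i=V_i\otimes\bH\) for
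vector spaces \(V_i\), and that \(p_1,p_2\) act on the first factor. By
Lemma~\ref{lem:class}, the loop gives a class in \(V_2\otimes\bH\) and a
homotopy between its two images. This is an element of
\(H_0(\operatorname{fib}(p_1-p_2)\otimes\bH)\). The fibre of a map of vector
spaces maps canonically to its shifted cokernel. With Lemma~\ref{lem:three},
we obtain the \emph{secondary trace}
\[
 \ell\in\coker(p_1-p_2:V_2\to V_1)\otimes\Omega_{A/k}.
\]
It is natural for morphisms that commute with \(p_1,p_2\) and act on the
\(V_i\) only. By Lemma~\ref{lem:class}, it can be computed using only
sufficiently small weights, or only sufficiently large ones.

\section{The parity class}

\subsection{The loop of an automorphism}

The boundary of \(X^{(2)}\) in \((\bP^n)^{(2)}\) is ample. A multiple of it is
thus the hyperplane at infinity for an embedding in some \(\bP^r\). Embed
\(\bP^r\) linearly in \(\bP=\bP^{2r}\), with affine part
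\(\bA=\bA^r\times\bA^r\) and hyperplane at infinity \(H\).

The automorphism of \(X^{(2)}\subset\bA^r\times0\) induced by \(g\) extends to
an automorphism \(\tilde g\) of \(\bA\). To see this, extend it and its inverse
to polynomial maps \(G,G'\) of \(\bA^r\). Then apply in turn
\((u,v)\mapsto(u,v+G(u))\), \((u,v)\mapsto(u-G'(v),v)\), and the interchange of
factors.

Let \(Z\subset\bP\times\bP\) be the closure of the graph of \(\tilde g\), with
projections \(p_1,p_2\). For each \(i\), the set \(Z\cap p_i^{-1}(\bA)\) is the
graph itself. A normal model \(Y\) dominating \(\Gamma\) gives a proper map
\(\theta_Y:Y^{(2)}\to Z\). Define
\[
 E_w=\varinjlim_YR\theta_{Y*}\cE_w\in\cD_Z(\bP\times\bP).
\]
Proposition~\ref{prop:frobenius} makes this a system.

\begin{proposition}\label{prop:system}
The system \(E\) is nuclear. Its global cohomology vanishes for
\(a,b\le1/(2d)\). Over \(\bA\times\bA\) it is the constant system given by the
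sheaf \(\underline I\) on \(X^{(2)}\), with the map \(F\) of
Proposition~\ref{prop:frobenius}.
\end{proposition}

\begin{proof}
The components of \(\cE_w\) are \(J\otimes J\), \(J'\), and
\(L=\eps(J\otimes J)\). Take their direct images on \(\Gamma^{(2)}\) and pass
to the colimit over \(Y\). For the first two, Theorem~\ref{thm:infinity}(3)
and the K\"unneth formula give almost coherent cohomology sheaves. For the
third, use the exact sequences
\begin{gather*}
 0\longrightarrow(J\otimes J)^\sigma\longrightarrow J\otimes J
 \xrightarrow{\ \eps\ }L\longrightarrow0,\\
 0\longrightarrow L\longrightarrow(J\otimes J)^\sigma
 \xrightarrow{\ \mu\ }\{f^2:f\in J\}\longrightarrow0 .
\end{gather*}
The last term is a Frobenius twist of \(J\). Modulo almost coherent families,
the \(i\)-th and \((i+1)\)-st direct images of \(L\) are therefore isomorphic.
They vanish for \(i>2n\), so all are almost coherent. Hence \(E\) is nuclear.

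The same descending induction, applied to global cohomology with
Theorem~\ref{thm:infinity}(2), proves the second assertion. For the third,
compare each sheaf for \(Y=X\) with the colimit over \(X^{(2)}\), and apply the
induction to the cones, using Theorem~\ref{thm:infinity}(1). On \(X^{(2)}\)
the map \(\mu\) is surjective, so \(\cE_w\simeq\underline I\) by
Lemma~\ref{lem:cartier}.
\end{proof}

By the choice of \(d\),
\[
 h_{(a,a/d)}=\max_i(1,|x_i|)^a,\qquad h_{(a/d,a)}=\max_i(1,|g_i|)^a .
\]
Thus \(p_{1*}E_{(a,a/d)}\) is constructed from the field \(K\) and the
coordinates \(x_i\) alone. The same construction for the coordinates \(g_i\)
gives \(p_{2*}E_{(a/d,a)}\). Any cofinal family of models may be used in
either case, so the automorphism \(g^*\) of \(K\) identifies these systems in
\(\cD(\bP)\).

This is a loop. The maps \(p_i\) respect the partition of rational points into
affine points and points at infinity. Its secondary trace therefore splits as
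\[
 \ell=\ell_{\mathrm{aff}}+\ell_\infty .
\]
Let \(\deg\) denote the sum of coefficients, with values in \(\Omega_{A/k}\).

\subsection{Small and large weights}

\begin{lemma}\label{lem:vanishing}
We have \(\deg\ell=0\) and \(\ell_\infty=0\).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:points}, \(\deg\ell\) is the secondary trace of the loop
obtained by taking global sections. For small weights this system is zero, by
Proposition~\ref{prop:system}.

Put \(H_i=p_i^*H\). For a fixed integer \(M\), twisting \(\cE_w\) by
\(\cO(-qH_1-qH_2)\) amounts to multiplying \(h_w\) by
\[
 \max_i(1,|x_i|)^M\,\max_i(1,|g_i|)^M .
\]
For \(a,b>4M\), this factor is at most \(h_{w/2}\). There are then natural
inclusions
\[
 \cE_{2w}\subseteq\cE_{3w/2}(-qH_1-qH_2)\subseteq\cE_{3w/2}(-qH_i)
 \subseteq\cE_{3w/2}.
\]
By the projection formula, for large weights \(F\) lifts to the endofunctor
\(\cO(-H_1-H_2)\otimes\Phi\). Its two direct images lift to
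\(\cO(-H)\otimes\Phi\), and \(g^*\) identifies these lifts. Hence \(\ell\) is
the image of the secondary trace of the lifted loop. The map
\(\cO(-H)|_y\to\cO|_y\) is zero for \(y\in H\), so Lemma~\ref{lem:points}
gives \(\ell_\infty=0\).
\end{proof}

\subsection{The affine terms}

Fix a total order on \(X(k)\), and let \(\operatorname{inv}(g)\) be the number
of pairs whose order is reversed by \(g\).

\begin{proposition}[Inversions]\label{prop:inversions}
For some \(s\in\F_2\),
\[
 \deg\ell_{\mathrm{aff}}=(\operatorname{inv}(g)+s\sigma)\,d\log\sigma .
\]
\end{proposition}

\begin{proof}
Restrict to the affine parts and identify the graph with \(\bA\). By
Proposition~\ref{prop:system}, \(\ell_{\mathrm{aff}}\) is the secondary trace
of the constant loop defined by the \(\tilde g\)-equivariant object
\((\underline I,F)\) of \(\cD(\bA)\). On equivariant compact objects, the
secondary trace factors through the class in \(HH_0\) of their category, with
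coefficients in \(\Phi\). It is therefore additive and cyclic, and it vanishes
when \(F\) is equivariantly null.

Use the notation of Section~\ref{sec:diagonal} with \(R=J=J'=k[x]\). Let
\(\fn\subset R\otimes R\) be the radical ideal of the preimage of
\(X^{(2)}(k)\), and put
\[
 G_j=\underline{I\cap\fn^j}\qquad(j\ge0).
\]
For \(l=0,1,2\) we have
\begin{equation}\label{eq:strict}
 \eps(I^l)\cap\fn^j=\eps(I^l\cap\fn^j).
\end{equation}
This can be checked near each rational point of \(X^{(2)}\). At a diagonal
point, \(\eps\) and \(I^l\) are homogeneous for the grading centred there. Off
the diagonal there is locally a function \(v\) with \(\eps v=1\), and every
invariant \(u\) equals \(\eps(vu)\).

By \eqref{eq:strict}, an invariant element of \(I\cap\fn^j\) is \(\eps z\) with
\(z\in\fn^j\). Its fourth power is the image under \(\eps\) of
\(z(\eps z)^3\in P_3\cap\fn^{4j}\). Also by \eqref{eq:strict}, the construction
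\eqref{eq:step} still applies to \(P_3\subseteq P_2\subseteq P_1\) after
intersection with \(\fn^{4j}\). Thus \(F\) restricts to compatible equivariant
maps \(G_j\to\Phi G_{4j}\). By cyclicity, all \(G_j\) with \(j\ge1\) have the
same secondary trace.

We show that this trace is zero. Let \(i^*\) be derived restriction to the
rational points of \(\bA\). The Rees algebra \(\bigoplus_j(\fn^j)^\sigma\) is
finitely generated, say in degrees at most \(c\). The module
\(\bigoplus_jG_j\) is finite over it, and hence so is
\(T=\bigoplus_jH_*(i^*G_j)\). Multiplication by a generator of degree \(l>0\),
followed by the transition \(T_{j+l}\to T_j\), is multiplication by a function
vanishing at the rational points. It is therefore zero. For large \(j\), the
space \(T_{j+c}\) is spanned by multiples of these generators, so
\(T_{j+c}\to T_j\) is zero.

The complexes \(i^*G_j\) have homology in the degrees \(0,\ldots,2r\). A
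composite of \(2r+1\) maps between such complexes, each zero on homology, is
null. This holds in the equivariant derived category as well. So
\(i^*G_{4j}\to i^*G_j\) is equivariantly null for large \(j\), and then so is
\(F\) on \(i^*G_j\). Since \(i^*\) induces an equivalence on traces, the
secondary trace of \(G_1\) vanishes.

It remains to compute with \(G_0/G_1\). This is the sum of the
\(\underline{P_y}\), where \(y\) runs over the rational points of \(X^{(2)}\)
off the diagonal and \(P_y\) is the ring of functions on the fibre over \(y\).
Each \(P_y\) is free of rank one over \(A\). If \(y\) is a pair of rational
points, then \(P_y=k\times k\) and \(F\) acts as \(F_y=1\); take as basis the
idempotent of the smaller point. If \(y\) is a conjugate pair, then
\(P_y\simeq\F_{q^2}\) and \(F_y=\sigma\); take as basis a root of one fixed
irreducible polynomial \(u^2+u+\lambda\) over \(k\).

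In these bases \(g\) has a monomial matrix \(\gamma\), with entries
\(\sigma^{b_y}\). Its Hochschild class is represented by
\(F\gamma^{-1}\otimes\gamma\), and equals
\[
 \tr(F\gamma^{-1}d\gamma)=\sum_yb_yF_y\,d\log\sigma .
\]
For a pair of rational points, \(b_y=1\) exactly when \(g\) reverses its order.
This gives the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Lemma~\ref{lem:vanishing} gives \(\deg\ell_{\mathrm{aff}}=0\). The elements
\(d\log\sigma\) and \(\sigma\,d\log\sigma\) are linearly independent over
\(k\). By Proposition~\ref{prop:inversions}, \(\operatorname{inv}(g)\) is even.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALNZ} S.~Asgarli, K.-W.~Lai, M.~Nakahara, and S.~Zimmermann,
\emph{Bijective Cremona transformations of the plane}, Selecta Math. (N.S.)
\textbf{28} (2022).

\bibitem{BS} S.~Bara\'nczuk and T.~\'Slusarski, \emph{Iterated Cartier flux
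and non-finite generation of tame polynomial automorphism groups over finite
fields}, arXiv:2608.24638.

\bibitem{Bartenwerfer} W.~Bartenwerfer, \emph{Die strengen metrischen
Kohomologiegruppen des Einheitspolyzylinders verschwinden}, Indag. Math.
\textbf{44} (1982), 101--106.

\bibitem{BFN} D.~Ben-Zvi, J.~Francis, and D.~Nadler, \emph{Integral transforms
and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc.
\textbf{23} (2010), 909--966.

\bibitem{BN} D.~Ben-Zvi and D.~Nadler, \emph{Nonlinear traces}, in Derived
algebraic geometry, Panor. Synth\`eses \textbf{55}, Soc. Math. France, 2021.

\bibitem{Berlekamp} E.~R.~Berlekamp, \emph{An analog to the discriminant over
fields of characteristic two}, J. Algebra \textbf{38} (1976), 315--317.

\bibitem{Cantat} S.~Cantat, \emph{Birational permutations}, C. R. Math. Acad.
Sci. Paris \textbf{347} (2009), 1289--1294.

\bibitem{Deligne} P.~Deligne, \emph{Fonctions \(L\) mod \(\ell^n\) et modulo
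\(p\)}, in Cohomologie \'etale, Lecture Notes in Math. \textbf{569}, Springer,
1977.

\bibitem{FK} K.~Fujiwara and F.~Kato, \emph{Foundations of rigid geometry I},
European Mathematical Society, 2018.

\bibitem{Fulton} W.~Fulton, \emph{A fixed point formula for varieties over
finite fields}, Math. Scand. \textbf{42} (1978), 189--196.

\bibitem{GR} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture Notes
in Math. \textbf{1800}, Springer, 2003.

\bibitem{GLU} A.~Genevois, A.~Lonjou, and C.~Urech, \emph{Cremona groups over
finite fields, Neretin groups, and non-positively curved cube complexes}, Int.
Math. Res. Not. IMRN (2024).

\bibitem{HSS} M.~Hoyois, S.~Scherotzke, and N.~Sibilla, \emph{Higher traces,
noncommutative motives, and the categorified Chern character}, Adv. Math.
\textbf{309} (2017), 97--154.

\bibitem{Kedlaya} K.~S.~Kedlaya, \emph{More \'etale covers of affine spaces in
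positive characteristic}, J. Algebraic Geom. \textbf{14} (2005), 187--192.

\bibitem{Kuroda} S.~Kuroda, \emph{Nagata's conjecture on a polynomial
automorphism in positive characteristic}, arXiv:2609.14611.

\bibitem{LS} J.~Lipman and A.~Sathaye, \emph{Jacobian ideals and a theorem of
Brian\c con--Skoda}, Michigan Math. J. \textbf{28} (1981), 199--222.

\bibitem{Ma} C.~Ma, \emph{Extremal derived length in the unipotent radicals of
Cartan-type automorphism groups}, arXiv preprint, September 2026.

\bibitem{MacLane} S.~MacLane, \emph{A construction for absolute values in
polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936), 363--395.

\bibitem{Maubach} S.~Maubach, \emph{Polynomial automorphisms over finite
fields}, Serdica Math. J. \textbf{27} (2001), 343--350.

\bibitem{MW} S.~Maubach and R.~Willems, \emph{Polynomial automorphisms over
finite fields: Mimicking non-tame and tame maps by the Derksen group},
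arXiv:0912.3387.

\bibitem{vdPut} M.~van der Put, \emph{Cohomology on affinoid spaces},
Compositio Math. \textbf{45} (1982), 165--198.

\bibitem{Serre} J.-P.~Serre, \emph{Endomorphismes compl\`etement continus des
espaces de Banach \(p\)-adiques}, Publ. Math. IH\'ES \textbf{12} (1962), 69--85.

\end{thebibliography}

\end{document}
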